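\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{exa}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\tM}{\widetilde{\mathcal M}}
\newcommand{\cO}{\mathcal O}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\HH}{\mathbb H}
\newcommand{\kb}{\bar k}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Pic}{Pic}
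\DeclareMathOperator{\SL}{SL}

\title[Orbital integrals and Prym varieties]
{Fourier transforms of semisimple orbital integrals and periods of Prym varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 22E35, 22E50; Secondary 14H40, 14H70}
\keywords{$p$-adic group, orbital integral, Gelfand--Graev formula, Prym variety}

\begin{document}

\begin{abstract}
Character formul\ae\ for reductive $p$-adic groups are stated in terms of
Fourier transforms of semisimple orbital integrals. For $\SL_2$ these are
Bessel functions, but no formula has been available in general.
We give one on the elliptic set of every reductive Lie algebra over every
$p$-adic field, with no restriction on $p$, on depth, or on ramification.
It expresses the Fourier transform as an oscillatory integral, over an affine
space, of periods of Prym varieties. Its stable form involves only the root
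system with its Galois action, and extends to arbitrary rank the Lie-algebra
version of the Gelfand--Graev character formula.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{History}

On a Cartan subalgebra of a real reductive Lie algebra, the Fourier transform
$\hat\mu_X$ of a regular semisimple orbital integral is a sum of exponentials
divided by the Weyl denominator. This formula of Harish-Chandra removes the
group from the problem and leaves only a torus and a Weyl group.

Nothing comparable has been known over a $p$-adic field, although the need is
the same. For example, the character formula of Fintzen, Kaletha and Spice
\cite{FKS} for regular supercuspidal representations is explicit except for the
functions $\hat\mu_X$ that occur in it. Waldspurger determined these functions
near infinity \cite[Proposition VIII.1]{Wal95}. Near zero they are governed by
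Shalika germs, which Kivinen and Tsai computed for tamely ramified elements of
$\mathfrak{gl}_n$ \cite{KT}. For $\mathfrak{sl}_2$ and odd $p$, Spice \cite{Spi}
evaluated them everywhere by reducing them to $p$-adic Bessel functions.
He pointed out that further progress would probably require a substitute for the
special co-ordinates that he used on $\SL_2$. Any general answer has to involve
the arithmetic of curves, since Hales \cite{Hal} found hyperelliptic curves in
the harmonic analysis of classical groups.

A second motivation comes from Langlands. The Gelfand--Graev formula \cite{GGP}
writes the stable characters of $\SL_2$ attached to an elliptic torus as the
Fourier coefficients, along that torus, of a single kernel built from a quadratic
character. Langlands \cite{Lan} took this kernel as the model for stable
transfer, and asked what happens for other groups. Johnstone \cite{Joh} treated
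the unramified torus of $\SL_n$ for odd primes $n$; see \cite{LN,Sun} for later
work on stable transfer and related kernels. We know of no earlier kernel for a
general root system, even on the Lie algebra.

Our substitute for Spice's co-ordinates is the shift-of-argument integrable
system of Mishchenko and Fomenko \cite{MF}, whose Hamiltonians are the invariants
of a pencil $x+\lambda Y_0$. That the fibres of such systems are open subsets of
generalised Jacobians is classical for matrices \cite{Bea,Gav}, and for general
groups it is an instance of the abelianisation of Higgs bundles
\cite{Fal,DG,Ngo}. The idea of integrating $p$-adically along the generic fibres
of a Hitchin system is due to Groechenig, Wyss and Ziegler \cite{GWZ}, who used it
to count points over the residue field. Here the curve is the projective line
over the $p$-adic field, and the Hitchin system is a partial compactification of
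the orbit of $X$ itself. The main point is that this compactification creates no
new critical points of the phase.

\subsection{Outline of the paper}

Let $G$ be semisimple and simply connected, of rank $\ell$ and with $N$ positive
roots, over a $p$-adic field $k$. Let $f_1,\dots,f_\ell$ be the basic invariants
of its Lie algebra, of degrees $d_1,\dots,d_\ell$. Given regular semisimple
elements $X$ and $Y$, with $Y$ elliptic, consider the $N$-dimensional affine space
of tuples $a=(a_i)$ of polynomials
\[
a_i(\lambda)=f_i(X)+a_{i1}\lambda+\dots+a_{i,d_i-1}\lambda^{d_i-1}+f_i(Y)\lambda^{d_i}.
\]
A general $a$ defines a Galois cover of $\PP$ whose group is the Weyl group,
hence a Prym variety $A_a$ of dimension $N-\ell$ with a distinguished volume form.
The stable form of our result reads
\[
e(G)\,\hat\mu^{\mathrm{st}}_X(Y)
=c\int\Phi\bigl(\pair{m(a)}Y\bigr)\,\sgn(a)\,\vol\bigl(A_a(k)\bigr)\,da .
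\]
Here $e(G)$ is the Kottwitz sign, $c$ is an explicit constant attached to $Y$,
$\Phi$ is the additive character, $m$ is linear, $\sgn(a)\in\{0,\pm1\}$, and the
integral is over any sufficiently large weighted ball. For $\SL_n$, the variety
$A_a$ is the Jacobian of a plane curve of degree $n$, and $\sgn(a)$ records whether
that curve has a rational divisor of degree one less than its genus.

We fix notation in \S\S\ref{sec:notn}--\ref{sec:orb}, and introduce the Prym
varieties in \S\ref{sec:prym}. Following the plan of \cite{Spi}, we define a
`mock-Fourier transform' in \S\ref{sec:mock}, and identify it with the true one
only later. The two are defined by truncations of quite different shapes, and
\S\ref{sec:higgs} supplies the geometry needed to compare them. The formula for an
individual orbit is Theorem \ref{thm:main}. In \S\ref{sec:stable} we combine it with
a theorem of Waldspurger on inner forms to obtain the stable formula (Theorem
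\ref{thm:stable}) and the Gelfand--Graev kernel (Corollary \ref{cor:GG}). We close
with the cases of $\SL_2$ and $\SL_n$.

The element $X$ is an arbitrary regular semisimple element throughout, but we
obtain a formula in terms of complete periods only for elliptic $Y$. Remark
\ref{rem:nonell} says what remains true for other $Y$.

\section{Notation}
\label{sec:notn}

Let $k$ be a finite extension of $\mathbb Q_p$, for any prime $p$, with algebraic
closure $\kb$ and with $q$ elements in its residue field. Fix a non-trivial
additive character $\Phi$ of $k$, and give $k$ the self-dual Haar measure.
A top-degree form $\omega$ on a smooth $k$-variety then defines a measure
$|\omega|$ on its $k$-points, for which subvarieties of smaller dimension have
measure $0$.

Let $G$ be a simply connected, semisimple $k$-group, with centre $Z$, adjoint
quotient $\bar G=G/Z$, and Lie algebra $\fg$. This loses nothing: an adjoint orbit
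of a general reductive group is a central translate of a finite union of orbits of
the simply connected cover of its derived group. Fix a non-degenerate, invariant,
symmetric bilinear form $\pair\cdot\cdot$ on $\fg$. We use it to identify $\fg$ with
its dual and to form gradients, and we transport it to all inner forms.

Choose homogeneous generators $f_1,\dots,f_\ell$ of $k[\fg]^G$. Their degrees satisfy
$d_i\ge2$ and $\sum(d_i-1)=N$, where $\dim\fg=2N+\ell$. Write
$\chi=(f_i):\fg\to\fc=\mathbb A^\ell$. The Weyl discriminant $D$ is a reduced
polynomial on $\fc$ of weighted degree $2N$. By Kostant \cite{Kos}, $\chi$ is flat,
its restriction to the regular elements is smooth and surjective with single
geometric orbits as fibres, and the $\nabla f_i(x)$ form a basis of the
centraliser of any regular $x$.

\begin{notn}
$T$ is a maximal $k$-torus of $G$, with Lie algebra $\ft$ and absolute Weyl group $W$,
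and $\bar T=T/Z$. We fix a regular element $Y_0\in\ft(k)$. The letter $Y$ denotes a
regular element of $\ft(k)$, possibly equal to $Y_0$, and $X$ denotes a regular
semisimple element of $\fg(k)$, with centraliser $T_X$.
\end{notn}

The torus $T$ is \emph{elliptic} if it has no non-trivial character defined over $k$.

\section{Orbital integrals}
\label{sec:orb}

The variety $O_X=\chi^{-1}(\chi(X))$ carries the symplectic form
$\sigma_x([u,x],[v,x])=\pair x{[u,v]}$. Let $\mu^{\mathrm{st}}_X$ be the Liouville measure
$|\sigma^N/N!|$ on the stable class $O_X(k)$, and $\mu_X$ its restriction to the open
and closed subset $\Ad(G(k))X$. Equivalently, $\mu_X$ is $|D(X)|^{1/2}$ times the
quotient of the Haar measures on $G(k)$ and $T_X(k)$ that are self-dual on their Lie
algebras. It is also a constant multiple of the restriction of the Leray measure
$|dx/d\chi|$, since both come from invariant forms.

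By Harish-Chandra \cite[Theorem 1.1]{HC}, the Fourier transform of $\mu_X$ with
respect to $\Phi(\pair\cdot\cdot)$ is represented on the regular semisimple set by a
locally constant function $\hat\mu_X$. We define $\hat\mu^{\mathrm{st}}_X$ in the same way.

\begin{lemma}
\label{lem:trunc}
Let $C$ be a compact open neighbourhood of $0$ in $\fg(k)$. Then
\[
\hat\mu_X(Y)=\int_{tC}\Phi(\pair xY)\,d\mu_X(x)
\]
for all $t\in k^\times$ with $|t|$ sufficiently large, locally uniformly in $Y$.
\end{lemma}

\begin{proof}
The characteristic function of $tC$ is the Fourier transform of a test function of
total mass $1$, whose support shrinks to $0$ as $|t|\to\infty$. The integral is the value at
$Y$ of the convolution of that test function with $\hat\mu_X$, and $\hat\mu_X$ is constant near $Y$.
\end{proof}

\section{Prym varieties}
\label{sec:prym}

Let $\lambda$ be the co-ordinate on $\PP$.

\begin{defn}
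Let $\cA$ be the affine space of tuples $a=(a_1,\dots,a_\ell)$ of polynomials
\[
a_i(\lambda)=\sum_{j=0}^{d_i-1}a_{ij}\lambda^j+f_i(Y_0)\lambda^{d_i},
\]
and $\cA_X$ the subspace where $a(0)=\chi(X)$. The $N$ co-ordinates on $\cA_X$ are the
$a_{ij}$ with $0<j<d_i$. For these indices, put
\[
da=\prod da_{ij}
\qquad\text{and}\qquad
\|a\|=\max|a_{ij}|^{1/(d_i-j)}.
\]
Define $m(a)\in\ft$ by $\pair{\nabla f_i(Y_0)}{m(a)}=a_{i,d_i-1}$ for all $i$.
We call $a\in\cA_X$ \emph{transversal} if the polynomial $D(a(\lambda))$, which has degree
exactly $2N$, has no repeated root.
\end{defn}

\begin{lemma}
\label{lem:bertini}
The transversal elements form a dense open subset of $\cA_X$.
\end{lemma}

\begin{proof}
Since $d_i\ge2$, the map $(a,\lambda)\mapsto a(\lambda)$ from $\cA_X\times\mathbb G_m$ to $\fc$ is
smooth. The inverse image of the divisor of $D$ is therefore reduced. As the
characteristic is $0$, its generic fibre over $\cA_X$ is geometrically reduced.
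Finally, $0$ is never a root.
\end{proof}

For transversal $a$, the \emph{cameral curve} $\widetilde C_a$ is the smooth projective
model of $\{(\lambda,v)\in\mathbb A^1\times\ft:\chi(v)=a(\lambda)\}$. It is a $W$-cover of $\PP$.
It is geometrically connected, because every root vanishes somewhere on each
component, so that every reflection preserves that component.

\begin{defn}
A \emph{Higgs bundle} is a $G$-torsor $E$ on $\PP$ together with a section $\varphi$ of
$\ad E(\infty)$. Its \emph{characteristic} is the tuple of polynomials $\chi(\varphi(\lambda))$.
Put $\varphi_\infty=(\varphi/\lambda)(\infty)$. We call $(E,\varphi)$ \emph{regular} if $\varphi_\infty$ and
all the $\varphi(\lambda)$ are regular. A \emph{framing} is a point $e$ of the fibre $E_\infty$ with
respect to which $\varphi_\infty=Y_0$.
\end{defn}

Recall that $(E,\varphi)$ is \emph{semistable} if, over $\kb$, every dominant character has
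degree at most $0$ on every parabolic reduction whose Lie algebra contains $\varphi$.

\begin{lemma}
\label{lem:transversal}
A Higgs bundle with transversal characteristic is regular and semistable.
\end{lemma}

\begin{proof}
For the first claim (cf.\ \cite[\S4.7]{Ngo}), it suffices to see that the
differential of $D\circ\chi$ vanishes at an irregular element $x$. Let $\mathfrak l$ be the
centraliser of the semisimple part of $x$. It is transversal at $x$ to the orbit, and
near $x$ the restriction of $D$ to $\mathfrak l$ is a unit times the discriminant $D_{\mathfrak l}$.
If $\mathfrak l$ has semisimple rank $1$, then $x$ is central in $\mathfrak l$ and $D_{\mathfrak l}$ is a
quadratic form on $[\mathfrak l,\mathfrak l]$. Otherwise the degree of $D_{\mathfrak l}$ exceeds that of
every basic invariant of $[\mathfrak l,\mathfrak l]$, so $D_{\mathfrak l}$ lies in the square of the ideal
that they generate; and they all vanish at $x$.

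If $\varphi$ lay in a proper parabolic subalgebra bundle, with nilradical $\mathfrak n$, then
$D(a(\lambda))$ would be divisible by the square of $\det(\ad\varphi\mid\mathfrak n)$, a polynomial
of degree $\operatorname{rank}\mathfrak n>0$. So there is no such reduction.
\end{proof}

We use the following facts about regular centralisers
(\cite{DG} and \cite[\S\S2.1--2.4]{Ngo}). The centralisers of the regular elements of $\fg$
descend to a smooth, commutative, $\mathbb G_m$-equivariant group scheme $J$ on $\fc$, which is the
same for all inner forms of $G$. The stack $[\fg^{\mathrm{reg}}/G]$ is a $J$-gerbe over $\fc$.
Pulling back along $a\in\cA_X$ gives a group scheme $J_a$ on $\PP$, with fibres $T_X$ at $0$ and
$T$ at $\infty$, and the locally defined regular Higgs bundles with characteristic $a$ form a
$J_a$-gerbe. For transversal $a$, the group $J_a$ is the sheaf of $W$-equivariant maps from
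$\widetilde C_a$ to $T$.

\begin{defn}
The \emph{generalised Prym variety} $P_a$ is the group of $J_a$-torsors on $\PP$ with a
trivialisation at $\infty$.
\end{defn}

Thus $P_a$ acts freely and transitively, by twisting, on the functor of framed regular
Higgs bundles with characteristic $a$. Since
$\Lie J_a=\bigoplus_i\cO(-(d_i-1)\infty)\,\nabla f_i$, the Lie algebra
$H^1(\PP,(\Lie J_a)(-\infty))$ of $P_a$ has as a basis the classes
\[
e_{ij}=[\lambda^{-j}\nabla f_i]\qquad(0<j<d_i)
\]
of \v Cech cocycles for the standard cover of $\PP$. Let $\omega_a$ be the invariant top-degree
form dual to this basis. Volumes on $P_a$ and its torsors are taken with respect to $|\omega_a|$.

Suppose that $a$ is transversal. Then $H^0(\PP,J_a)=T^W=Z$, so changing the trivialisation at
$\infty$ gives an exact sequence
\begin{equation}
\label{eq:ext}
1\to\bar T\to P_a\to A_a\to1 ,
\end{equation}
which defines $A_a$. This is the \emph{Prym variety} of $\widetilde C_a$, an abelian variety of
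dimension $N-\ell$ (see \cite{Fal,DG} and \cite[\S\S4.7, 4.10]{Ngo}; our proofs use only its
definition). On Lie algebras, \eqref{eq:ext} carries $\nabla f_i(Y_0)\in\ft$ to
$\pm e_{i,d_i-1}$. We measure volumes on $A_a$ and its torsors by the form dual to the remaining
$e_{ij}$.

It remains to record the rational conjugacy class of $X$.

\begin{defn}
\label{defn:obs}
Let $a\in\cA_X(k)$ be transversal. Write $P_a(k)^0$ for the kernel of the map
$P_a(k)\to H^1(k,T_X)$ given by restriction to $0$; it is open and of finite index.
The elements $X$ and $Y_0$ trivialise the above $J_a$-gerbe over $0$ and $\infty$, and so define a
relative class
\[
o_a(X,Y_0)\in H^2_{\text{\'et}}(\PP_k,\{0,\infty\};J_a).
\]
Put $\varepsilon_X(a)=1$ if this class vanishes, and $\varepsilon_X(a)=0$ otherwise.
\end{defn}

Here relative cohomology means the cohomology of the sheaf of sections of $J_a$ that equal
$1$ at $0$ and $\infty$. So $\varepsilon_X(a)=1$ exactly when there is a framed Higgs bundle over $k$
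with characteristic $a$ and with $(E_0,\varphi(0))\cong(G,X)$. In that case, the set of all such
is a principal homogeneous space for $P_a(k)^0$.

\section{A mock-Fourier transform}
\label{sec:mock}

\begin{defn}
\label{defn:mock}
If $T$ is elliptic, then put
\[
M_{X,n}(Y)=\int_{\substack{a\in\cA_X(k)\\ \|a\|\le q^n}}
\Phi\bigl(\pair{m(a)}Y\bigr)\,\varepsilon_X(a)\,\vol\bigl(P_a(k)^0\bigr)\,da .
\]
\end{defn}

The integrand is defined almost everywhere, by Lemma \ref{lem:bertini}. We shall see in
Theorem \ref{thm:main} that it is absolutely integrable.

A framing of a trivial bundle extends uniquely to a trivialisation. Framed Higgs bundles
whose underlying bundle is trivial are therefore the same as pencils $\varphi=x+\lambda Y_0$ with
$x\in\fg$. Write $a(x)=\chi(x+\lambda Y_0)$. Since $a_{i,d_i-1}(x)=\pair{\nabla f_i(Y_0)}x$, the
element $m(a(x))$ is the orthogonal projection of $x$ on $\ft$, and so
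\begin{equation}
\label{eq:phase}
\pair{m(a(x))}Y=\pair xY .
\end{equation}

\begin{lemma}
\label{lem:angle}
If $x\in O_X(\kb)$ and the pencil $x+\lambda Y_0$ is regular, then $a:O_X\to\cA_X$ is smooth at $x$,
and $\sigma^N/N!=\pm\omega_a\wedge da$ there. Such points $x$ exist. In particular,
$a:O_X\to\cA_X$ is dominant.
\end{lemma}

\begin{proof}
We compute the action of $e_{ij}$ at $x$. Put $\eta=\lambda^{-j}\nabla f_i(\varphi)$, and write
$\eta=\eta_++\eta_-$ with $\eta_+\in\fg[\lambda]$ and $\eta_-\in\lambda^{-1}\fg[\lambda^{-1}]$.
Over the dual numbers $\kb[\epsilon]$, the twisted bundle has transition function
$\exp(\epsilon\eta)$. We trivialise it by means of $\exp(\epsilon\eta_+)$ and
$\exp(-\epsilon\eta_-)$, and this respects the framing since $\eta_-(\infty)=0$. The Higgs field
becomes $\varphi\pm\epsilon[\eta_+,\varphi]$. Now $\eta_+(0)$ is the coefficient of $\lambda^j$ in
$\nabla f_i(x+\lambda Y_0)$, which is $\nabla a_{ij}(x)$. Thus $e_{ij}$ moves $x$ in the direction
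\[
v_{ij}=\pm[\nabla a_{ij}(x),x],
\]
which, up to sign, is the Hamiltonian vector field of $a_{ij}$.

Because $P_a$ acts freely and preserves the characteristic, the $N$ vectors $v_{ij}$ are
independent and tangent to the fibre. Hence the differentials $da_{ij}$ are independent on $O_X$
at $x$, and the $v_{ij}$ span a Lagrangian subspace. If $w_{ij}$ lifts $\partial/\partial a_{ij}$,
then $\sigma(v_{ij},w_{i'j'})=\pm\delta_{ii'}\delta_{jj'}$. So the Pfaffian of $\sigma$ in the basis
$(v,w)$ is $\pm1$, which is the asserted equality.

For existence, take $x=X_1+f$, where $X_1\in\ft(\kb)$ is conjugate to $X$ and $f$ is a sum of
non-zero simple root vectors for $T$. For every $v\in\ft$, the element $v+f$ is regular and
$\chi(v+f)=\chi(v)$ \cite{Kos}.
\end{proof}

Definition \ref{defn:mock} thus amounts to truncating the orbit by the condition
$\|a(x)\|\le q^n$. In general this condition cuts out an unbounded set, because the pencils fill out only an
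open part of each Prym torsor. Lemma \ref{lem:trunc} therefore does not apply to it.

\section{Higgs bundles on the projective line}
\label{sec:higgs}

\subsection{Compactness}

We quote the following theorem. The first assertion is the case $t=0$ of
\cite[Theorem 1(a)]{FZ}, since $\cO(\infty)\cong\Omega^1(0+2\infty)$. The second, which may be
checked over $\kb\cong\mathbb C$, is due to Faltings \cite{Fal} for the canonical twist; see
\cite[\S2.8]{Sch} for an arbitrary twist.

\begin{thm}
\label{thm:moduli}
Semistable Higgs bundles form an open substack $\mathcal H$, of finite type, of the stack of all
Higgs bundles, and $\mathcal H$ has a quasi-projective good moduli space $H$. The morphism
$H\to\bigoplus_iH^0(\PP,\cO(d_i\infty))$ given by the characteristic is proper.
\end{thm}

\begin{notn}
$\cM$ is the stack of framed semistable Higgs bundles, and $a:\cM\to\cA$ is the characteristic.
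We identify $\fg$ with the open substack of $\cM$ where $E$ is trivial. In particular, $0\in\cM$
denotes the pencil $\lambda Y_0$.
\end{notn}

The group $\mathbb G_m$ acts on $\cM$: the element $t$ pulls $E$ back along $\lambda\mapsto\lambda/t$
and replaces $\varphi(\lambda)$ by $t\varphi(\lambda/t)$. This extends scalar multiplication on $\fg$,
and multiplies $a_{ij}$ by $t^{d_i-j}$.

\begin{lemma}
\label{lem:rigid}
A framed Higgs bundle over $\kb$ has no non-trivial automorphism. A global section of $\ad E$ that
commutes with $\varphi$ and vanishes at $\infty$ is $0$.
\end{lemma}

\begin{proof}
The characteristic polynomial, in a faithful representation, of such an automorphism or section is
constant on $\PP$. Its value at $\infty$ shows that the automorphism is everywhere unipotent, and the
section everywhere nilpotent. Both are semisimple on the dense open set where $\varphi$ is regular
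semisimple.
\end{proof}

\begin{prop}
\label{prop:proper}
$\cM$ is a quasi-projective scheme. If $T$ is elliptic, then $a:\cM(k)\to\cA(k)$ is a proper map of
topological spaces.
\end{prop}

\begin{proof}
By Lemma \ref{lem:rigid}, $\cM$ is an algebraic space. The morphism $\cM\to\mathcal H$ is affine
and $\mathcal H\to H$ is cohomologically affine, so $\cM\to H$ is affine by Serre's criterion
\cite[Proposition 3.3]{Alp}. This proves the first claim.

Let $H'\subset H$ be the closed subscheme lying over $\cA$. Since $\chi^{-1}(\chi(Y_0))=G/T$, the
inverse image of $H'$ in $\mathcal H$ is $[\cM/T]$. Good moduli spaces commute with base change,
so, over an affine open subset of $H'$, the map $\cM\to H'$ has the form
$\operatorname{Spec}R\to\operatorname{Spec}R^T$. By Theorem \ref{thm:moduli}, it suffices to show that
such a map is proper on $k$-points.

Let $k'/k$ be a finite Galois extension that splits $T$. The algebra $R\otimes k'$ is generated by
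finitely many $T$-eigenfunctions $u$. The norm $\mathrm N u\in R$ is an eigenfunction for a character
defined over $k$, so it lies in $R^T$. At a $k$-point we have $|\mathrm Nu|=|u|^{[k':k]}$. The
inverse image of a compact set is therefore closed and bounded.
\end{proof}

\subsection{The boundary}

Let $\tM\to\cM$ be the $G$-torsor of points $e_0\in E_0$, and let $r:\tM\to\fg$ be the value of
$\varphi(0)$ with respect to $e_0$. Put $h_Y=\pair{m(a)}Y$, a regular function on $\cM$ and on $\tM$.

\begin{prop}
\label{prop:smooth}
The morphism $r$ is smooth of relative dimension $\dim\fg$. The morphism
$(r,h_Y):\tM\to\fg\times\mathbb A^1$ is smooth at every point where $r$ is nilpotent, except for the
points above $0\in\cM$.
\end{prop}

\begin{proof}
We work over $\kb$. Put $V=\ad E$, which is self-dual, and identify $\Omega^1$ with $\cO(-0-\infty)$ by
means of $d\lambda/\lambda$. By the deformation theory of Higgs bundles (\cite{BR},
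\cite[\S4.14]{Ngo}), the relative tangent and obstruction spaces of $r$ are $\HH^1$ and $\HH^2$ of the
complex
\[
K=\bigl[V(-0-\infty)\xrightarrow{\ \ad\varphi\ }V(-0)\bigr]
\]
in degrees $0$ and $1$. By Serre duality, $\HH^2(K)$ is dual to the space of global sections of
$V(-\infty)$ that commute with $\varphi$. So $\HH^0(K)=\HH^2(K)=0$ by Lemma \ref{lem:rigid}, and
$\dim\HH^1(K)=\dim\fg$ by Riemann--Roch.

A variation $\dot\varphi$ of $\varphi$, regular near $\infty$, changes $a_i$ by
$\pair{\nabla f_i(\varphi)}{\dot\varphi}$. It therefore changes $a_{i,d_i-1}$ by
$\pair{\nabla f_i(Y_0)}{\dot\varphi(\infty)}$, and $h_Y$ by $\pair{\dot\varphi(\infty)}Y$. Let
$V'\subset V(-0)$ be the kernel of this last functional. It contains the image of $\ad\varphi$, since
$[Y_0,\fg]$ is orthogonal to $Y$. For the subcomplex $K'=[V(-0-\infty)\to V']$, we obtain an exact sequence
\[
\HH^1(K)\xrightarrow{\ dh_Y\ }\kb\longrightarrow\HH^2(K').
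\]
By Serre duality again, $\HH^2(K')$ is dual to the space of global sections $s$ of $V$ with
$[s,\varphi]=0$ and $s(\infty)\in\kb Y$. So $(r,h_Y)$ is smooth unless there is such a section with
$s(\infty)=Y$.

Suppose that there is one. Then $\chi(s)$ is constant, so $s$ is everywhere conjugate to $Y$. The
points of $E$ with respect to which $s=Y$ form a reduction $E_T$ to $T$ that contains the framing, and
$\varphi$ is a section of $\ft\otimes\cO(\infty)$. Semistability, applied to all Borel subgroups
containing $T$, shows that $E_T$ has degree $0$, hence is trivial. Our point therefore lies above a
pencil $x+\lambda Y_0$ with $x\in\ft$. If $r$ is nilpotent, then $x=0$.
\end{proof}

It follows that $\cM$ is smooth, and that $a(0):\cM\to\fc$ is flat with fibres $\cM_c$ of pure dimension
$2N$.

\begin{lemma}
\label{lem:dense}
For every $c\in\fc(\kb)$, we have $\dim(\cM_c\smallsetminus\fg)<2N$. In particular, $\fg$ is dense in $\cM$.
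\end{lemma}

\begin{proof}
We work over $\kb$. Only finitely many bundles $E$ occur in $\cM$. By Grothendieck's classification, a
non-trivial one comes from a cocharacter $\nu\ne0$ of $T$, and
$\ad E=(\ft\otimes\cO)\oplus\bigoplus_\alpha\cO(\pair\alpha\nu)$. Since $G$ is simply connected, $\nu$ lies
in the coroot lattice, so it is not minuscule. Thus $\pair\alpha\nu\le-2$ for some root $\alpha$.

We bound the dimension of the variety of pairs $(e,\varphi)$ that make $E$ into a point of $\cM_c$.
The possible values of $\varphi_\infty$ lie in a proper linear subspace of $\ad E_\infty$, because
$\cO(\pair\alpha\nu+1)$ has no sections. The conjugates of the regular element $Y_0$ span $\fg$, so $e$ is
confined to a subvariety of $E_\infty$ of dimension at most $\dim G-1$.

For fixed $e$, the fields $\varphi$ with $\varphi_\infty=Y_0$ form an affine space under $H^0(\ad E)$, if
there are any. Their values $\varphi(0)$ fill out a translate of the parabolic subalgebra $\fp$ defined by
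$\nu$. On this translate, the top-degree parts of the equations $f_i=c_i$ are the $f_i|_\fp$. These cut out
the nilpotent elements of $\fp$, which have codimension $\ell$. So the condition $\chi(\varphi(0))=c$ has
codimension at least $\ell$.

Finally, $\operatorname{Aut}E$ has dimension $h^0(\ad E)$, and acts freely on the pairs by Lemma
\ref{lem:rigid}. The locus in $\cM_c$ with underlying bundle $E$ thus has dimension at most
$\dim G-1-\ell=2N-1$.
\end{proof}

\begin{lemma}
\label{lem:volume}
The invariant top-degree form $dg\wedge dx$ on the open subset $G\times\fg$ of $\tM$ extends to a nowhere
vanishing form $\widetilde\omega$ on $\tM$.
\end{lemma}

\begin{proof}
The tangent space to $\tM$ is $\HH^1$ of the complex $[V(-0-\infty)\to V]$. This complex is its own Serre
dual, and its $\HH^0$, hence also its $\HH^2$, vanishes. Applying duality to the universal family, we see that
the tangent bundle of $\tM$ is isomorphic to its dual. The square of the canonical bundle therefore has a
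nowhere vanishing section. As $G$ is semisimple, every unit on $G\times\fg$ is constant, so this section
restricts to a constant multiple of $(dg\wedge dx)^{\otimes2}$. Since $G\times\fg$ is dense in the smooth
variety $\tM$, the rational form $dg\wedge dx$ has neither zeros nor poles.
\end{proof}

From now on we regard $\mu_X$ as a measure on $\cM(k)$, concentrated on $\fg(k)$. By Lemmas
\ref{lem:dense} and \ref{lem:volume},
\begin{equation}
\label{eq:leray}
dg\times\mu_X=\text{constant}\cdot\bigl|\widetilde\omega/d(\chi\circ r)\bigr|
\quad\text{on the closed submanifold $r^{-1}(\Ad(G(k))X)$ of $\tM(k)$.}
\end{equation}
The map $\tM(k)\to\cM(k)$ is a surjective submersion, since $H^1(k,G)$ is trivial by Kneser's theorem. In
particular, $\mu_X$ is finite on compact subsets of $\cM(k)$.

\subsection{Far from zero}

\begin{prop}
\label{prop:vanish}
If $\Omega$ is a compact open subset of $\cM(k)$ that does not contain $0$, then
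\[
\int_{t\Omega}\Phi(h_Y)\,d\mu_X=0
\]
for all $t\in k^\times$ with $|t|$ sufficiently large, locally uniformly in $Y$.
\end{prop}

\begin{proof}
The integral equals $|t|^N\int_\Omega\Phi(t\,h_Y)\,d\mu_{X/t}$. By compactness, it suffices to prove the
following for each $z\in\Omega$ and each regular $Y_1\in\ft(k)$: if $\Omega'$ and $\Upsilon$ are compact open
subsets of sufficiently small neighbourhoods of $z$ and $Y_1$, then
\begin{equation}
\tag{$*$}\label{eq:local}
\int_{\Omega'}\Phi(t\,h_Y)\,d\mu_{X/t}=0
\quad\text{for all $Y\in\Upsilon$, once $|t|$ is large.}
\end{equation}

If $a(0)\ne0$ at $z$, then we may assume that $a(0)$ is bounded away from $0$ on $\Omega'$. Since
$\chi(X/t)\to0$, the support of $\mu_{X/t}$ eventually misses $\Omega'$.

Otherwise, lift $z$ to $\tilde z\in\tM(k)$; then $r(\tilde z)$ is nilpotent. By Proposition
\ref{prop:smooth}, there are analytic co-ordinates of the form $(r,h,y,Y)$, with $h=h_Y$, on a neighbourhood of
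$(\tilde z,Y_1)$ in $\tM(k)\times\ft(k)$. After shrinking the neighbourhood, $|\widetilde\omega|$ is a constant
multiple of $dr\,dh\,dy$ on it. The characteristic function of $\Omega'\times\Upsilon$ is the integral along the
fibres of $\tM(k)\to\cM(k)$ of a test function $b$ supported in this chart. By \eqref{eq:leray}, the left side
of \eqref{eq:local} is a multiple of
\[
\int\Bigl(\iint b(r,h,y,Y)\,\Phi(th)\,dh\,dy\Bigr)d\mu_{X/t}(r).
\]
Since $b$ is locally constant and compactly supported, the integral over $h$ vanishes for all $(r,y,Y)$ once
$|t|$ is large.
\end{proof}

\section{An integral formula}
\label{sec:main}

\begin{thm}
\label{thm:main}
Suppose that $T$ is elliptic. For every regular semisimple $X\in\fg(k)$ and every regular $Y\in\ft(k)$,
\[
\hat\mu_X(Y)=M_{X,n}(Y)=\int_{\substack{a\in\cA_X(k)\\ \|a\|\le q^n}}
\Phi\bigl(\pair{m(a)}Y\bigr)\,\varepsilon_X(a)\,\vol\bigl(P_a(k)^0\bigr)\,da
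\]
for all sufficiently large $n$, locally uniformly in $Y$. The integral converges absolutely.
\end{thm}

\begin{proof}
Let $\Omega_0\subset\cM(k)$ be the set where $|a_{ij}|\le1$ for $0\le j<d_i$. It is open, it contains $0$, and
it is compact by Proposition \ref{prop:proper}. Choose a compact open neighbourhood $C$ of $0$ in
$\fg(k)\cap\Omega_0$, and take $|t|=q^n$. Apply Lemma \ref{lem:trunc} and \eqref{eq:phase} to $C$, and
Proposition \ref{prop:vanish} to $\Omega_0\smallsetminus C$. For large $n$, we obtain
\[
\hat\mu_X(Y)=\int_{t\Omega_0}\Phi(h_Y)\,d\mu_X
=\int_{\|a(x)\|\le q^n}\Phi\bigl(\pair{m(a(x))}Y\bigr)\,d\mu_X(x),
\]
and the domain of integration has finite measure.

The variety $O_X$ is irreducible, so Lemmas \ref{lem:bertini} and \ref{lem:angle} show that $a(x)$ is
transversal for almost every $x$. By Lemmas \ref{lem:transversal} and \ref{lem:angle} and Fubini's theorem, the
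push-forward of $\mu_X$ to $\cA_X(k)$ has density
\[
a\longmapsto\vol\bigl\{x\in\Ad(G(k))X:a(x)=a\bigr\}
\]
with respect to $da$, the volume being taken with respect to $|\omega_a|$.

For transversal $a$, the fibre $\cM(a)$ of $\cM$ over $a$ consists of all framed Higgs bundles with characteristic
$a$, and these are regular, again by Lemma \ref{lem:transversal}. By Lemma \ref{lem:dense},
$\dim(\cM(a)\smallsetminus\fg)<N$ for all $a$ outside a proper closed subvariety of $\cA_X$. For such $a$, the
density is therefore the volume of the set of all points of $\cM(a)(k)$ with $(E_0,\varphi(0))\cong(G,X)$. By the
comments after Definition \ref{defn:obs}, this is $\varepsilon_X(a)\vol(P_a(k)^0)$.
\end{proof}

\begin{rem}
\label{rem:nonell}
Ellipticity was used only to know that $\Omega_0$ is compact. For any $T$, and any compact open neighbourhood
$\Omega$ of $0$ in $\cM(k)$, we still have $\hat\mu_X(Y)=\int_{t\Omega}\Phi(h_Y)\,d\mu_X$ for $|t|$ large. If $T$ is
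not elliptic, however, then $P_a(k)$ is not compact, and the fibre integrals are truncated periods. We have not
evaluated them.
\end{rem}

\section{Stable orbital integrals}
\label{sec:stable}

Throughout this section, $T$ is elliptic.

\subsection{A Gelfand--Graev formula}

Let $G^*$ be the quasi-split inner form of $G$, and $\kappa:\fc\to\Lie G^*$ a Kostant section. We identify $Y_0$
with $\kappa(\chi(Y_0))$, and $T$ with its centraliser. Twisting $G^*$ by a class $\xi\in H^1(k,\bar T)$ gives an
inner form $G_\xi$ that contains $T$, and the pair $(G,Y_0)$ arises in this way. The Kottwitz sign
\cite{Kot83} defines a character $e(\xi)=e(G_\xi)$, namely
\[
e:H^1(k,\bar T)\longrightarrow H^2(k,Z)\xrightarrow{\ \rho\ }H^2(k,\mu_2)=\{\pm1\},
\]
where $\rho$ is half the sum of the positive roots.

The measure $\mu^{\mathrm{st}}_X$ depends only on $\chi(X)$, so it makes sense on each $\Lie G_\xi$ (where it may be
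$0$). We need the following theorem of Waldspurger \cite{Wal97}; see also \cite{KP}. It is usually stated with a
quotient of Weil constants, which equals the quotient of Kottwitz signs by \cite[Proposition 4.3]{Kal}.

\begin{thm}[Waldspurger]
\label{thm:wald}
The number $S(X,Y)=e(G)\,\hat\mu^{\mathrm{st}}_X(Y)$ depends only on $\chi(X)$ and $\chi(Y)$, and not on the inner form
$G$ of $G^*$ or on the choice of $Y$ in its stable class.
\end{thm}

Let $a\in\cA_X(k)$ be transversal, and put $\bar J_a=J_a/Z$. The section $\kappa$ is homogeneous up to conjugation by
the cocharacter $\rho^\vee$ of $\bar G^*$. So $\kappa(a(\lambda))$ is a regular Higgs field on a $\bar G^*$-bundle $E_a$
of degree $\rho^\vee\in\pi_1(\bar G^*)$, with $\varphi_\infty=Y_0$. (The sign of the degree is immaterial, since
$2\rho^\vee$ lies in the coroot lattice.) Twisting $E_a$ identifies $\bar J_a$-torsors with $\bar G^*$-Higgs bundles of
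characteristic $a$. These torsors have no automorphisms, because over $\kb$ we have
$H^0(\PP,\bar J_a)=H^0(\PP,J_a)/Z=1$.

\begin{defn}
\label{defn:sgn}
Let $B_a$ be the variety of $\bar J_a$-torsors $Q$ on $\PP$ \emph{of degree $\rho^\vee$}, that is, those for which the twist
of $E_a$ by $Q$ has degree $0$. Let $\sgn(a)$ be the average of $e(Q_\infty)$ over $Q\in B_a(k)$, or $0$ if $B_a(k)$ is
empty.
\end{defn}

We shall see in a moment that $B_a(k)$, if non-empty, is a compact principal homogeneous space for $A_a(k)$. Under this
action the class $Q_\infty\in H^1(k,\bar T)$ is translated by the boundary homomorphism of \eqref{eq:ext}. Therefore
$\sgn(a)\in\{0,\pm1\}$.

Give $\ft(k)$ the self-dual measure $dm$ and $\bar T(k)$ the corresponding Haar measure, and put
\[
\tau(T)=\frac{\vol(\bar T(k))}{\#H^1(k,\bar T)}.
\]
For almost every $m\in\ft(k)$, define
\[
\Theta_n(X,m)=\int_{\substack{a\in\cA_X(k),\ \|a\|\le q^n\\ m(a)=m}}
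\sgn(a)\,\vol\bigl(A_a(k)\bigr)\prod_{0<j<d_i-1}da_{ij}.
\]
This integral has dimension $N-\ell$.

\begin{thm}
\label{thm:stable}
For every regular semisimple $X$ and every regular $Y\in\ft(k)$,
\[
e(G)\,\hat\mu^{\mathrm{st}}_X(Y)=\tau(T)\int_{\ft(k)}\Phi(\pair mY)\,\Theta_n(X,m)\,dm
\]
for all sufficiently large $n$, locally uniformly in $Y$.
\end{thm}

\begin{proof}
Write $\cM^\xi(a)$ for the fibre over a transversal $a$ of the moduli space attached to $G_\xi$. Summing Theorem
\ref{thm:main} over the rational classes in $\Lie G_\xi$ with invariants $\chi(X)$, and using Theorem \ref{thm:wald}, gives
\begin{equation}
\tag{$\dag$}\label{eq:xi}
S(X,Y)=e(\xi)\int_{\|a\|\le q^n}\Phi\bigl(\pair{m(a)}Y\bigr)\vol\bigl(\cM^\xi(a)(k)\bigr)\,da .
\end{equation}
(Every $k$-point of $\cM^\xi(a)$ is counted, because $E_0$ is always a trivial torsor.)

The geometric cohomology of the pair $(\PP,\infty)$ with coefficients in $Z$ vanishes in degrees $0$ and $1$, and is
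$\pi_1(\bar G^*)$ in degree $2$. Hence $G_\xi$-bundles trivialised at $\infty$ are the same as $\bar G_\xi$-bundles of degree $0$
trivialised at $\infty$. After untwisting by $\xi$, we find that $\cM^\xi(a)$ classifies points $Q$ of $B_a$ together with an
isomorphism of $\bar T$-torsors $Q_\infty\cong\xi$. Thus $B_a=\cM^\xi(a)/\bar T$, on which $A_a$ acts freely and transitively,
and $Q\in B_a(k)$ lifts to $\cM^\xi(a)(k)$ exactly when $Q_\infty\cong\xi$. In particular, $B_a(k)$ is compact, and
\[
\sum_{\xi\in H^1(k,\bar T)}e(\xi)\vol\bigl(\cM^\xi(a)(k)\bigr)
=\vol'\bigl(\bar T(k)\bigr)\,\sgn(a)\,\vol\bigl(A_a(k)\bigr),
\]
where $\vol'$ is normalised by the basis $\nabla f_i(Y_0)$ of $\ft$.

The $a_{i,d_i-1}$ are the co-ordinates of $m(a)$ in the dual basis, so
\[
\vol'(\bar T(k))\prod_ida_{i,d_i-1}=\vol(\bar T(k))\,dm .
\]
Averaging \eqref{eq:xi} over $\xi$ now gives the result.
\end{proof}

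In the Gelfand--Graev formula, it is the spectral parameter that runs over the torus. We obtain that form by
exchanging the two variables.

\begin{cor}
\label{cor:GG}
Let $X\in\fg(k)$ be regular and elliptic. Then, for every regular $Y\in\ft(k)$,
\[
|D(X)|^{1/2}\,e(G)\,\hat\mu^{\mathrm{st}}_Y(X)
=\tau(T_X)\,|D(Y)|^{1/2}\int_{\ft(k)}\Phi(\pair mY)\,\Theta_n(X,m)\,dm
\]
for all sufficiently large $n$, locally uniformly in $Y$.
\end{cor}

\begin{proof}
Write $\mu'_X$ for the Liouville measure on the $\bar G(k)$-orbit of $X$. Let $L$ be a compact open subgroup of $\bar G(k)$, and
consider the function $g\mapsto\Phi(\pair{\Ad(g)X}Y)$ on $\bar G(k)$. No non-zero nilpotent element commutes with $Y$, so, by
non-stationary phase, the average of this function under left translation by $L$ has compact support. By Lemma \ref{lem:trunc},
with $C$ stable under $L$, that average has integral $\vol(\bar T_X(k))|D(X)|^{-1/2}\hat\mu'_X(Y)$. The same holds for right
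translation, with $X$ and $Y$ exchanged. Both averages have the same integral as the two-sided average, so
\[
\vol(\bar T_X(k))\,|D(X)|^{-1/2}\,\hat\mu'_X(Y)=\vol(\bar T(k))\,|D(Y)|^{-1/2}\,\hat\mu'_Y(X).
\]
The stable class of $Y$ consists of $\#H^1(k,\bar T)/\#H^1(k,\bar G)$ orbits under $\bar G(k)$ \cite[\S\S1, 10]{Kot86}, and
similarly for $X$. Summing over both stable classes and using Theorem \ref{thm:wald}, we get
\[
\tau(T_X)\,|D(X)|^{-1/2}S(X,Y)=\tau(T)\,|D(Y)|^{-1/2}S(Y,X).
\]
Now apply Theorem \ref{thm:stable}.
\end{proof}

The factor $|D(Y)|^{1/2}$ plays the part of the formal degree, and the kernel $\Theta_n$ does not depend on $Y$.

\subsection{Examples}

The periods that occur above are familiar arithmetic invariants. If $A$ is an abelian variety of dimension $g$, with N\'eron
differential $\omega^{\circ}$ and with $\mathsf A$ the special fibre of its N\'eron model, and if the ring of integers of $k$ has
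measure $1$, then the volume of $A(k)$ with respect to $|\omega|$ is
\[
|\omega/\omega^{\circ}|\;q^{-g}\,\#\mathsf A(\mathbb F_q).
\]

\begin{exa}
Let $G=\SL_2$, with the trace form and $f_1=-\det$. Let $Y_0=\bigl(\begin{smallmatrix}0&1\\ \theta&0\end{smallmatrix}\bigr)$
with $\theta$ a non-square, and let $\sgn_\theta$ be the character of $k^\times$ attached to $k(\sqrt\theta)$. Then
$a=f_1(X)+b\lambda+\theta\lambda^2$, the cameral curve is a conic, and $A_a$ and $B_a$ are points. On $\ft^\perp$ the form $f_1$ is
the norm form of $k(\sqrt\theta)$. So $a$ comes from a pencil in $\mathfrak{sl}_2(k)$ exactly when $f_1(X)-b^2/4\theta$ is a norm.
As $-\theta$ is a norm, Theorem \ref{thm:stable} becomes
\[
\hat\mu^{\mathrm{st}}_X(sY_0)=\tfrac12\vol'(\bar T(k))\int_{|b|\le q^n}\Phi(sb)\,\sgn_\theta\bigl(b^2-4\theta f_1(X)\bigr)\,db ,
\]
a Bessel integral of Poisson type.

As a check, let $p$ be odd, let the conductor of $\Phi$ be the ring of integers, let $\theta=f_1(X)$ be a unit, and let
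$|s|\le1$. The sign is $-1$ on a set of measure $2/(q+1)$, and $\vol'(\bar T(k))=(q+1)/q$. So the right side is $-2q^{-1}$.
This agrees with \cite{Spi}, where each of the two unramified orbits contributes the constant term $-q^{-1}$ and the other
terms cancel.
\end{exa}

\begin{exa}
Let $G$ be an inner form of $\SL_d$, and let $f_2,\dots,f_d$ be the coefficients of the characteristic polynomial, indexed by
degree. A transversal $a$ defines a smooth plane curve $C_a$ of degree $d$ and genus $g=(d-1)(d-2)/2$, with affine equation
\[
F(\lambda,y)=y^d+a_2(\lambda)y^{d-2}+\dots+a_d(\lambda)=0 .
\]
It meets the line $\lambda=0$ in the eigenvalues of $X$, and the line at infinity in those of $Y_0$. By the spectral correspondence
\cite{Bea}, $A_a$ is the Jacobian of $C_a$ and $B_a\cong\Pic^{g-1}C_a$. Up to sign, the volume form is the wedge product of the usual
differentials $\lambda^iy^j\,d\lambda/F_y$ with $i+j\le d-3$.

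For $Q\in B_a(k)$, the Brauer class of the inner form defined by $Q_\infty$ is, up to sign, the obstruction $\beta$ to representing
$Q$ by a line bundle over $k$. Since $d\beta=0$, the Kottwitz sign of that form is $\binom d2\beta=(g-1)\beta$. By Lichtenbaum
\cite{Lic}, $\Pic^{g-1}C_a$ has a $k$-point, and $(g-1)\beta$ vanishes exactly when $C_a$ has a $k$-rational divisor of degree $g-1$
(see \cite[\S8]{PS}). Therefore
\[
\sgn(a)=\begin{cases}
1,&\text{if $C_a$ has a $k$-rational divisor of degree $g-1$,}\\
-1,&\text{otherwise.}
\end{cases}
\]
In other words, the quadratic character of Gelfand and Graev is replaced by the `deficiency' of Poonen and Stoll. For odd $d$ the
sign is always $1$. In particular, on the elliptic set of $\mathfrak{sl}_3$, and for all $p$, the stable Fourier transform is an
oscillatory integral of the periods of a three-parameter family of plane cubics.
\end{exa}

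\end{document}
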